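\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\gap}{\operatorname{gap}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Separating families for semialgebraic sets \\ and colorings of orientation covers}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine asymptotically how many polynomials are needed to describe an arbitrary semialgebraic set in dimension $d$. Every semialgebraic subset of a $d$-dimensional real algebraic set is a Boolean combination of $2^d+O(d^5)$ polynomial inequalities, and every such algebraic set has a semialgebraic subset that requires at least $2^d-1$ polynomials. The upper bound of Marshall and Walter was of order $4^d$. If sets of lower dimension are ignored, the answer becomes $2^{d-1}+O(d^4)$. The proof rests on a coloring of a finite covering space in which the color of a point can be recovered from few polynomial signs.
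\end{abstract}

\section{Introduction}
Suppose $V\subset\R^N$ is a real algebraic set of dimension $d\geq 1$, and $S_1,\ldots,S_k$ are semialgebraic subsets of $V$. Say that polynomials $f_1,\ldots,f_m$ {\em describe} these sets on $U\subset V$ if, for $x\in U$, the signs $\sgn f_i(x)\in\{-1,0,1\}$ determine which of the $S_l$ contain $x$. When $k=1$ and $U=V$, the $f_i$ are called a {\em separating family}. A description is {\em generic} if $U=V\setminus W$ for an algebraic set $W$ of dimension less than $d$. No bound is placed on the degrees. We write $p_k(V)$ for the least $m$ such that any $k$ semialgebraic subsets can be described on $V$ by $m$ polynomials, and $\bar p_k(V)$ for the corresponding number for generic descriptions. The number $p(V)=p_1(V)$ is the {\em $p$-invariant} of $V$.

For sets of a special shape, the number of polynomials needed is known exactly. By the theorem of Br\"ocker and Scheiderer \cite{Brocker,Scheiderer}, a basic open set can be defined by $d$ strict inequalities, and a basic closed set by $d(d+1)/2$ weak ones. Averkov and Br\"ocker \cite{AB} showed that $d$ weak inequalities suffice for a $d$-dimensional polyhedron in $\R^d$.

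For arbitrary semialgebraic sets, even the finiteness of $p(V)$ is not obvious. Using the reduced theory of quadratic forms, Marshall and Walter \cite{MW} obtained the bound $4^{d-1}-2^{d-1}+1$ for the generic problem, and hence a bound of order $4^d$ for $p(V)$; see \cite{ABR,Marshall} for accounts of this and the related complexity invariants. This left open the true rate of growth, and we know of no later improvement of the base $4$. Our main result gives the asymptotic value, including the leading constant.

\begin{thmintro}[See Theorems \ref{thm:exact} and \ref{thm:lower}]
\label{thmintro:main}
For every real algebraic set $V$ of dimension $d\geq1$,
\[
2^d-1\;\leq\; p(V)\;\leq\; 2^d+51d^5.
\]
In particular, $p(\R^d)\sim 2^d$ as $d\to\infty$.
\end{thmintro}

The same argument treats several sets at once, with an error term that is logarithmic in their number. For generic descriptions this gives an exact growth rate in each fixed dimension.

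\begin{thmintro}[See Theorems \ref{thm:generic}, \ref{thm:exact} and \ref{thm:lower}]
\label{thmintro:several}
Let $V$ be as above, let $k\geq 1$, and set $\nu=d+\lceil\log_2k\rceil$. Then
\begin{align*}
k\,2^{d-1}&\;\leq\;\bar p_k(V)\;\leq\; k\,2^{d-1}+50d^3\nu,\\
k(2^d-1)&\;\leq\; p_k(V)\;\leq\; k\,2^d+51d^4\nu.
\end{align*}
In particular, $\bar p_k(V)/k\to2^{d-1}$ as $k\to\infty$.
\end{thmintro}

\begin{remintro}
Call a description {\em strict} if it uses only the truth values of the inequalities $f_i>0$. We prove the upper bounds with strict descriptions and the lower bounds for all descriptions, so the theorems hold with either convention. The constants have not been optimized, and for small $d$ the bound of Marshall and Walter is better than ours.
\end{remintro}

\begin{remintro}
The main contribution is the upper bounds. We recall an exponential lower bound for the generic problem being attributed to Min\'a\v{c} and Smith, and we claim no novelty for the lower bound on $\bar p_1(V)$. Both lower bounds are proved below by one short counting argument.
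\end{remintro}

To explain the upper bound, resolve the boundary of a set $S$ into a divisor with normal crossings, as in the work of Acquistapace, Andradas and Broglia on the separation problem \cite{AAB}. Along a curve where $d-1$ branches meet, $S$ is locally given by a truth table with one entry for each of $2^{d-1}$ orthants. We would like to store each entry as the sign of one polynomial, and to use a few further polynomials to say which entry should be consulted. This is the scheme of the address function in Boolean complexity. However, the orthants admit no global numbering. They are organized by a covering space, and keeping a separate table on each of $d+1$ trivializing charts would multiply the bound by $d+1$.

One therefore wants to {\em color} this covering space, that is, to cover it by few closed sets each of which injects into the base. Such colorings are familiar in topology; for example, Aarts, Fokkink and Vermeer \cite{AFV} showed that $d+2$ colors suffice for a free involution in dimension $d$. Here we have the additional requirement that the color of a point be recoverable from few polynomial signs. We meet it by sorting the sheets according to a real valued key and using the position of a sheet as its color. At most $2d$ sheets at a time are close to a tie, and these receive spare colors by hashing.

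Section \ref{s:covers} constructs the covering space and shows that each color costs one polynomial. Section \ref{s:upper} produces the coloring and deduces the upper bounds. Section \ref{s:lower} proves the lower bounds and ends with some questions.

\section{Normal crossings and orientation covers}
\label{s:covers}
Throughout, the ground field is $\R$. We fix $V$ of dimension $d\geq1$ and semialgebraic subsets $S_l\subset V$, now indexed by $l\in\Z/k$. We use \cite{BCR} for the basic facts on real algebraic sets.

\subsubsection*{A model with $d$ smooth divisors}
We need Hironaka's theorem \cite{Hironaka} in the following form: a smooth quasi-projective $\R$-variety is isomorphic to the complement of a simple normal crossings divisor in a smooth projective $\R$-variety.

Let $X^\circ$ be a smooth open subscheme of the Zariski closure of $V$, of pure dimension $d$, whose complement has dimension less than $d$. It need not be connected, and each of its components has Zariski dense real points. Fix finitely many polynomials defining the $S_l$. After shrinking $X^\circ$, each of them is, on each component of $X^\circ$, either zero or invertible. Then each $S_l$ meets $M^\circ:=X^\circ(\R)$ in a union of connected components of $M^\circ$.

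\begin{lem}
\label{lem:model}
There is a smooth projective compactification $X$ of $X^\circ$ whose boundary is a simple normal crossings divisor $D_1+\cdots+D_d$, where each $D_i$ is smooth, though possibly empty or disconnected.
\end{lem}

\begin{proof}
Start from any smooth projective compactification with simple normal crossings boundary $D$. Let $D^{(i)}$ be the locus where at least $i$ components of $D$ meet. Blow up $D^{(d)}$, then the strict transform of $D^{(d-1)}$, and so on down to $D^{(2)}$. For $i\geq2$, let $D_i$ be the final strict transform of the exceptional divisor created from $D^{(i)}$, and let $D_1$ be the strict transform of $D$.

In \'etale local coordinates, this is the toric modification given by barycentric subdivision of an orthant. It is smooth, its rays correspond to the nonempty sets of branches of $D$, and its cones correspond to chains of such sets. The divisor $D_i$ is the union of the divisors attached to sets of size $i$. These are pairwise disjoint, since a chain contains at most one set of each size.
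\end{proof}

Put $M=X(\R)$. This is a compact manifold of dimension $d$. By a {\em regular} function or section on $M$ we mean a rational one on $X$ that is defined at every point of $M$. The regular functions $z_az_b/\sum_c z_c^2$, where the $z_a$ are homogeneous coordinates, identify $M$ with an algebraic set in a Euclidean space \cite[Theorem 3.4.4]{BCR}. Let $L_i={\mathcal O}_X(D_i)$, and let $s_i$ be its canonical section.

\begin{lem}
\label{lem:charts}
There are regular sections $h_{ij}$ of $L_i$ on $M$, for $1\leq i\leq d$ and $0\leq j\leq d$, such that the sets
\[
U_j=\{x\in M: h_{ij}(x)\neq0\text{ for all }i\}
\]
are Zariski dense and cover $M$. There are also regular functions $\rho_j\geq 0$ on $M$ with $\{\rho_j>0\}=U_j$ and $\sum_j\rho_j=1$.
\end{lem}

\begin{proof}
For large $m$, the bundle $L_i(2m)$ is globally generated, and $(\sum z_c^2)^m$ trivializes ${\mathcal O}(2m)$ along $M$. Thus $L_i$ has a regular section that is nonzero at any prescribed finite set of points of $M$.

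Suppose $U_0,\ldots,U_{j-1}$ have been constructed, and let $Y_j$ be the complement of their union, so that $Y_0=M$. Choose a point on each irreducible component of the algebraic sets $M$ and $Y_j$, and take the $h_{ij}$ to be nonzero at all these points. Then $U_j$ is Zariski dense, and $\dim Y_{j+1}<\dim Y_j$ unless $Y_j$ is empty. Hence $Y_{d+1}$ is empty. Finally, choose regular functions $r_j\geq0$ with zero sets $M\setminus U_j$, and put $\rho_j=r_j/(r_0+\cdots+r_d)$.
\end{proof}

\subsubsection*{The orientation cover}
Let $\widehat M$ be the space of triples $(x,[o],l)$. Here $x\in M$ and $l\in\Z/k$, while $o=(o_1,\ldots,o_d)$ consists of an orientation of each real line $L_i(x)$, and $[o]$ is its class under the identification $o\sim-o$. The projection $\pi:\widehat M\to M$ is a principal covering for the abelian group
\[
\Lambda=\bigl(\{\pm1\}^d/\pm1\bigr)\times\Z/k,
\]
which we write additively. Its order $n$ satisfies
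\begin{equation}
\label{eqn:n}
n=k\,2^{d-1}\leq2^{\nu-1},\qquad \nu=d+\lceil\log_2k\rceil.
\end{equation}
We refer to the points of a fiber as {\em sheets}. Comparing $o_i$ with the orientation given by $h_{ij}$ defines locally constant maps
\[
a_j:\pi^{-1}(U_j)\longrightarrow\Lambda,\qquad a_j(\sigma+\lambda)=a_j(\sigma)+\lambda.
\]
Over $M^\circ$, the sections $s_i$ orient the $L_i$, so they define sections $\sigma_l:M^\circ\to\widehat M$, one for each $l\in\Z/k$. For $x\in M^\circ\cap U_j$, the element $a_j(\sigma_l(x))$ is determined by $l$ and the signs at $x$ of the $d$ rational functions $h_{ij}/s_i$.

\subsubsection*{One function for each color}
Call a subset of $\widehat M$ a {\em color class} if it is closed and meets every fiber of $\pi$ in at most one point.

\begin{prop}
\label{prop:separation}
If $Z$ is a color class, there is a regular function $t$ on $M$ with the following property. Whenever $x\in M^\circ$ and $\sigma_l(x)\in Z$, we have $t(x)>0$ if $x\in S_l$, and $t(x)<0$ if $x\notin S_l$.
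\end{prop}

\begin{proof}
Let $A$ (resp.\ $B$) be the set of $x\in M^\circ$ such that, for some $l$, we have $\sigma_l(x)\in Z$ and $x\in S_l$ (resp.\ $x\notin S_l$). We seek $t$ positive on $A$ and negative on $B$.

Fix $z\in M$. Since $Z$ is a color class, over a small neighborhood $U$ of $z$ it lies in the image of a single local section $([o],l)$ of $\pi$. Choose smooth generators $e_i$ of $L_i$ on $U$ with orientations $o_i$, and put $y_i=s_i/e_i$. Those $y_i$ that vanish at $z$ are part of a coordinate system centered at $z$. Shrink $U$ to a box in these coordinates on which the other $y_i$ have constant sign. Then
\[
(A\cup B)\cap U\subset U^+\cup U^-,\qquad U^{\pm}=\{x\in U:\pm y_i(x)>0\text{ for }1\leq i\leq d\}.
\]
Each of $U^\pm$ is empty or a connected subset of $M^\circ$, so it is contained in $S_l$ or disjoint from $S_l$. Therefore it meets at most one of $A$ and $B$. If $y_i(z)\neq0$ for some $i$, then one of $U^\pm$ is empty.

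It follows that $F=\overline A\cap\overline B$ lies in $D_1\cap\cdots\cap D_d$. In particular, $F$ is finite and disjoint from $A\cup B$. If $z\in F$, then $y=(y_1,\ldots,y_d)$ is a coordinate system at $z$, and after replacing $o$ by $-o$ if necessary, we have $A\cap U\subset U^+$ and $B\cap U\subset U^-$.

Let $f=(f_1,\ldots,f_m)$ generate the ideal of polynomials vanishing on $F$ in the Euclidean space containing $M$; take $f=(1)$ if $F$ is empty. We claim that for each $z\in M$ there is a vector $v\in\R^m$ such that, near $z$,
\begin{equation}
\label{eqn:margin}
\langle v,f\rangle\geq\|f\|\ \text{ on }A,\qquad \langle v,f\rangle\leq-\|f\|\ \text{ on }B.
\end{equation}
If $z\notin F$, a neighborhood of $z$ misses $A$ or $B$, and one of $v=\pm2f(z)/\|f(z)\|$ works. If $z\in F$, then $\|f\|\leq c\sum|y_i|$ near $z$ for some constant $c$. The differentials of the $f_a$ span the cotangent space of $M$ at $z$, so we can choose $v$ with
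\[
\langle v,f\rangle=(c+1)(y_1+\cdots+y_d)+O(\|y\|^2).
\]
Since $\sum y_i=\pm\sum|y_i|$ on $U^\pm$, the claim follows.

The conditions \eqref{eqn:margin} are convex in $v$. A partition of unity therefore gives a continuous map $v:M\to\R^m$ satisfying them on all of $A$ and $B$. By the Stone--Weierstrass theorem, there is a polynomial map $w:M\to\R^m$ with $\|w-v\|<1$ everywhere. As $f$ has no zero on $A\cup B$, the function $t=\langle w,f\rangle$ has the required signs.
\end{proof}

\section{Upper bounds}
\label{s:upper}
In this section we cover $\widehat M$ by slightly more than $n$ color classes, in such a way that a class containing a given point can be found from a small amount of information. Set
\[
H=n^{3d+3},\qquad \delta=\frac1{7(d+1)^2\,d!\,H^d},\qquad Q=\frac{4(d+1)H}{\delta}.
\]
Thus $Q=28(d+1)^3\,d!\,H^{d+1}$ is an integer. We have $28(d+1)^3d!<2^{5+3d+d^2}\leq2^{3(d+1)^2}$, so \eqref{eqn:n} gives
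\begin{equation}
\label{eqn:Q}
Q<2^{3(d+1)^2\nu}.
\end{equation}
Suppose $\sigma\in\widehat M$ lies over a point $x\in U_0\cap\cdots\cap U_d$. A {\em reading} of $\sigma$ is a tuple
\[
\bigl(q_0,\ldots,q_d;\,a_0(\sigma),\ldots,a_d(\sigma)\bigr)\in\{0,\ldots,Q\}^{d+1}\times\Lambda^{d+1}
\]
such that $|q_j/Q-\rho_j(x)|\leq1/Q$ for all $j$.

\begin{prop}
\label{prop:coloring}
There are color classes $Z_c\subset\widehat M$, indexed by a set $C$ with at most $n+24d^3\nu$ elements, and a map
\[
\gamma:\{0,\ldots,Q\}^{d+1}\times\Lambda^{d+1}\longrightarrow C,
\]
such that $\sigma\in Z_{\gamma(\mathbf r)}$ whenever $\mathbf r$ is a reading of $\sigma$.
\end{prop}

If $n=1$, then $\widehat M$ is itself a color class, so in proving the proposition we assume $n\geq2$. We need two lemmas.

\subsubsection*{Keys with few ties}
Given functions $\kappa_0,\ldots,\kappa_d:\Lambda\to\{0,\ldots,H\}$, define the {\em key} and the {\em gap} of a sheet $\sigma$ over $x\in M$ by
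\[
K(\sigma)=\sum_{j\,:\,x\in U_j}\rho_j(x)\,\kappa_j(a_j(\sigma)),\qquad
\gap(\sigma)=\min_{\lambda\neq0}|K(\sigma+\lambda)-K(\sigma)|.
\]
Both are continuous on $\widehat M$, because $\kappa_j$ is bounded and $\rho_j$ vanishes outside $U_j$.

\begin{lem}
\label{lem:keys}
The $\kappa_j$ can be chosen so that, over each point of $U_0\cap\cdots\cap U_d$, at most $2d$ sheets have gap at most $6\delta$.
\end{lem}

\begin{proof}
First regard the values $\kappa_j(\lambda)$ as independent variables. Consider a tuple $(b_0,\ldots,b_d)\in\Lambda^{d+1}$ together with a forest on the vertex set $\Lambda$ having $d+1$ edges $(\lambda_e,\mu_e)$, $0\leq e\leq d$. To these data attach the square matrix $B$ with entries
\[
B_{ej}=\kappa_j(b_j+\lambda_e)-\kappa_j(b_j+\mu_e).
\]
The differences of a function along the edges of a forest can be prescribed arbitrarily, and distinct columns of $B$ involve disjoint sets of variables. Hence $\det B$ is a nonzero polynomial, of degree at most $1$ in each variable. There are at most $n^{3d+3}=H$ choices of the data. The product of all these determinants is thus a nonzero polynomial of degree at most $H$ in each variable, so it is nonzero at some point with all coordinates in $\{0,\ldots,H\}$. We define the $\kappa_j$ by such a point.

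Each $B$ is now an invertible integer matrix with entries of absolute value at most $H$. By Cramer's rule, the entries of $B^{-1}$ have absolute value at most $d!\,H^d$.

Let $\sigma$ be a sheet over $x\in U_0\cap\cdots\cap U_d$. Join distinct $\lambda,\mu\in\Lambda$ by an edge if $|K(\sigma+\lambda)-K(\sigma+\mu)|\leq6\delta$. Suppose that at least $2d+1$ vertices of this graph are not isolated. Then a spanning forest has at least $d+1$ edges. Choose $d+1$ of them, and form $B$ with $b_j=a_j(\sigma)$. For the column vector $\rho=(\rho_j(x))_j$, every entry of $B\rho$ has absolute value at most $6\delta$. Applying $B^{-1}$ gives
\[
1=\sum_j\rho_j(x)\leq(d+1)^2\,d!\,H^d\cdot6\delta=\tfrac67,
\]
a contradiction.
\end{proof}

The second lemma is the usual probabilistic construction of a family of hash functions.

\begin{lem}
\label{lem:hash}
There is a family $\Phi$ of at most $(2d+1)\nu$ maps $\Lambda\to\{1,\ldots,4d\}$ with the following property. For every $\lambda\in\Lambda$ and every $T\subset\Lambda\setminus\{\lambda\}$ with $|T|\leq2d$, some $\varphi\in\Phi$ satisfies $\varphi(\lambda)\notin\varphi(T)$.
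\end{lem}

\begin{proof}
A uniformly random map fails for a given pair $(\lambda,T)$ with probability at most $1/2$. There are at most $n^{2d+1}$ pairs. For $(2d+1)\nu$ independent random maps, the probability that all of them fail for some pair is at most $n^{2d+1}2^{-(2d+1)\nu}$, which is less than $1$ by \eqref{eqn:n}.
\end{proof}

\subsubsection*{The coloring}
\begin{proof}[Proof of Proposition \ref{prop:coloring}]
Fix $\kappa_j$ and $\Phi$ as in the two lemmas. We use color classes of two kinds.

For $0\leq r<n$, let $Z_r$ consist of those $\sigma$ such that $\gap(\sigma)\geq\delta$ and exactly $r$ sheets in the fiber of $\sigma$ have key smaller than $K(\sigma)$. The number of such sheets is locally constant on the closed set $\{\gap\geq\delta\}$, so $Z_r$ is closed. Two distinct sheets of positive gap in one fiber have different keys, and hence different numbers of sheets below them. Thus $Z_r$ is a color class.

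For $0\leq j\leq d$, $\varphi\in\Phi$ and $1\leq v\leq4d$, let $Z_{j,\varphi,v}$ consist of those $\sigma$ such that
\begin{itemize}
\item[i)] $\rho_j(\pi(\sigma))\geq1/(2d+2)$;
\item[ii)] $\gap(\sigma)\leq3\delta$ and $\varphi(a_j(\sigma))=v$; and
\item[iii)] every other sheet $\tau$ in the fiber of $\sigma$ with $\varphi(a_j(\tau))=v$ has $\gap(\tau)\geq4\delta$.
\end{itemize}
Condition (i) defines a closed subset of $\widehat M$ on which $a_j$ is defined and locally constant. Therefore $Z_{j,\varphi,v}$ is closed. Conditions (ii) and (iii) prevent it from containing two sheets of one fiber, so it is a color class. The total number of classes is at most
\[
n+(d+1)\cdot(2d+1)\nu\cdot4d\;\leq\; n+24d^3\nu.
\]

It remains to define $\gamma$. Its value on a tuple that is not a reading is irrelevant. Suppose $(q_0,\ldots,q_d;b_0,\ldots,b_d)$ is a reading of a sheet $\sigma$ over $x$. For $\lambda\in\Lambda$, put
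\[
\widetilde K(\lambda)=\sum_j\frac{q_j}{Q}\,\kappa_j(b_j+\lambda),\qquad
\widetilde g(\lambda)=\min_{\mu\neq\lambda}|\widetilde K(\mu)-\widetilde K(\lambda)|.
\]
These numbers depend only on the tuple. Since $(d+1)H/Q=\delta/4$, they satisfy
\begin{equation}
\label{eqn:error}
|\widetilde K(\lambda)-K(\sigma+\lambda)|\leq\delta/4,\qquad
|\widetilde g(\lambda)-\gap(\sigma+\lambda)|\leq\delta/2.
\end{equation}

Suppose first that $\widetilde g(0)\geq2\delta$. Let $r$ be the number of $\lambda$ with $\widetilde K(\lambda)<\widetilde K(0)$, and let $\gamma$ take the value $r$. By \eqref{eqn:error}, we have $\gap(\sigma)\geq\delta$, and $K(\sigma+\lambda)-K(\sigma)$ has the same sign as $\widetilde K(\lambda)-\widetilde K(0)$ for every $\lambda$. Thus $\sigma\in Z_r$.

Suppose instead that $\widetilde g(0)<2\delta$, so that $\gap(\sigma)\leq3\delta$. Choose $j$ with $q_j$ maximal. Since one of the numbers $\rho_0(x),\ldots,\rho_d(x)$ is at least $1/(d+1)$, we have
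\[
\rho_j(x)\geq\frac1{d+1}-\frac2Q\geq\frac1{2d+2}.
\]
Let $T=\{\lambda\neq0:\widetilde g(\lambda)\leq5\delta\}$. For $\lambda\in T$ we have $\gap(\sigma+\lambda)\leq6\delta$, so $|T|\leq2d$ by Lemma \ref{lem:keys}. By Lemma \ref{lem:hash}, we can choose $\varphi\in\Phi$ such that $v:=\varphi(b_j)$ does not lie in $\varphi(b_j+T)$. Let $\gamma$ take the value $(j,\varphi,v)$; all these choices are made from the tuple alone.

Conditions (i) and (ii) hold for $\sigma$. If $\lambda\neq0$ and $\varphi(b_j+\lambda)=v$, then $\lambda\notin T$, and so $\gap(\sigma+\lambda)\geq4\delta$ by \eqref{eqn:error}. This is condition (iii). Hence $\sigma\in Z_{j,\varphi,v}$.
\end{proof}

\subsubsection*{From colors to polynomials}
A reading can be obtained from few inequalities by means of a Gray code.

\begin{lem}
\label{lem:gray}
If $Q<2^b$, there are polynomials $P_1,\ldots,P_b$ in one variable such that, for $\xi\in[0,1]$, the truth values of the inequalities $P_u(\xi)>0$ determine an integer $q\in\{0,\ldots,Q\}$ with $|q/Q-\xi|\leq1/Q$.
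\end{lem}

\begin{proof}
Choose distinct words $w_0,\ldots,w_Q\in\{\pm1\}^b$ such that consecutive words differ in exactly one position. Let $P_u=\pm\prod(\xi-q/Q)$, where the product runs over those $q\in\{1,\ldots,Q\}$ for which $w_{q-1}$ and $w_q$ differ in position $u$. Choose the signs so that the sign vector at $\xi=0$ is $w_0$. The sign vector on $(q/Q,(q+1)/Q)$ is then $w_q$. At $\xi=q/Q$ with $q\geq1$, exactly one $P_u$ vanishes. Counting zero as negative, we obtain there either $w_{q-1}$ or $w_q$. In every case, the index of the resulting word has the required property.
\end{proof}

\begin{thm}
\label{thm:generic}
Any $k$ semialgebraic subsets of a real algebraic set of dimension $d\geq1$ have a strict generic description by at most $k\,2^{d-1}+50d^3\nu$ polynomials.
\end{thm}

\begin{proof}
By \eqref{eqn:Q}, we can apply Lemma \ref{lem:gray} with $b=3(d+1)^2\nu$. For each color class $Z_c$ of Proposition \ref{prop:coloring}, let $t_c$ be the function provided by Proposition \ref{prop:separation}. Consider the following rational functions on $X$:
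\[
h_{ij}/s_i,\qquad P_u(\rho_j),\qquad t_c.
\]
Their number is at most
\[
d(d+1)+3(d+1)^3\nu+n+24d^3\nu\;\leq\; n+50d^3\nu.
\]

Let $x\in M^\circ\cap U_0\cap\cdots\cap U_d$, and suppose we know which of these functions are positive at $x$. For each $l$, the functions of the first two types determine a reading $\mathbf r$ of $\sigma_l(x)$. If $c=\gamma(\mathbf r)$, then $\sigma_l(x)\in Z_c$, so $x\in S_l$ if and only if $t_c(x)>0$. Thus we know which $S_l$ contain $x$. The points of $V$ to which this argument does not apply lie in an algebraic set of dimension less than $d$.

Finally, the ring of rational functions on $X$ is the total ring of fractions of the coordinate ring of the union of the $d$-dimensional components of $V$. Outside an algebraic subset of dimension less than $d$, each of our functions is therefore a quotient $g/h$ of polynomials with $h$ nowhere zero. We replace it by the polynomial $gh$, which has the same sign there.
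\end{proof}

\begin{thm}
\label{thm:exact}
Any $k$ semialgebraic subsets of a real algebraic set $V$ of dimension at most $d$ have a strict description on all of $V$ by at most $k\,2^d+51d^4\nu$ polynomials, where $\nu=d+\lceil\log_2k\rceil$.
\end{thm}

\begin{proof}
We use induction on $d\geq0$. If $V$ is finite, interpolation gives one polynomial for each set. Since the bound increases with $d$, we may now assume $\dim V=d\geq1$.

Theorem \ref{thm:generic} gives a strict description on $V\setminus W$, where $W\subset V$ is algebraic of dimension less than $d$. The induction hypothesis gives a strict description of the sets $S_l\cap W$ on $W$. Take both families, together with one nonnegative polynomial whose zero set is $W$. The last polynomial tells us which of the two descriptions applies at a given point. Since $d^3+(d-1)^4\leq d^4$, the total number of polynomials is at most
\[
\bigl(k\,2^{d-1}+50d^3\nu\bigr)+\bigl(k\,2^{d-1}+51(d-1)^4\nu\bigr)+1\;\leq\; k\,2^d+51d^4\nu.\qedhere
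\]
\end{proof}

\section{Lower bounds}
\label{s:lower}
We now place all possible truth tables along a single curve. At suitable test points near a general point of that curve, each polynomial contributes only one bit of information about the table.

\subsubsection*{Leading coefficients along a flag}
Since $\dim V=d$, there is an open semialgebraic subset $\Omega\subset V$ that is an analytic manifold, and on which suitable affine functions $x_1,\ldots,x_{d-1},t$ define an analytic isomorphism with $(-1,1)^d$. Let $E$ be the set of $\varepsilon\in\{-1,0,1\}^{d-1}$ whose zero entries form an initial segment, possibly empty. Let $E^\circ=\{\pm1\}^{d-1}\subset E$. Then
\[
|E|=1+2+\cdots+2^{d-1}=2^d-1,\qquad |E^\circ|=2^{d-1}.
\]

Suppose $f$ is an analytic function on $\Omega$ that is not identically zero. Put $f^{(0)}=f$. For $1\leq i\leq d-1$, write
\[
f^{(i-1)}=x_i^{m_i}g_i,\qquad f^{(i)}=g_i|_{x_i=0},
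\]
where $g_i$ is analytic in $(x_i,\ldots,x_{d-1},t)$ and $m_i=m_i(f)\geq0$ is chosen so that $f^{(i)}$ is not identically zero. The {\em leading coefficient} $f^*=f^{(d-1)}$ is a nonzero analytic function of $t$ alone.

\begin{lem}
\label{lem:test}
Suppose we are given finitely many such functions $f$, and a number $\tau\in(-1,1)$ at which none of their leading coefficients vanishes. For every $\varepsilon\in E$, there is a point of $\Omega$ with $t=\tau$ and $\sgn x_i=\varepsilon_i$ at which each of the functions satisfies
\[
\sgn f=\varepsilon_1^{m_1(f)}\cdots\varepsilon_{d-1}^{m_{d-1}(f)}\,\sgn f^*(\tau),
\]
with the convention $0^0=1$.
\end{lem}

\begin{proof}
Choose $x_{d-1},\ldots,x_1$ in this order. As long as $\varepsilon_i\neq0$, each $f^{(i)}$ is nonzero at the coordinates already chosen. Taking $x_i$ of sign $\varepsilon_i$ and sufficiently small, we get $\sgn f^{(i-1)}=\varepsilon_i^{m_i}\sgn f^{(i)}$. At the remaining steps we have $\varepsilon_i=0$, and the same formula holds with $x_i=0$.
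\end{proof}

\subsubsection*{A construction}
The next result completes the proofs of Theorems \ref{thmintro:main} and \ref{thmintro:several}.

\begin{thm}
\label{thm:lower}
If $V$ is a real algebraic set of dimension $d\geq1$, then $p_k(V)\geq k(2^d-1)$ and $\bar p_k(V)\geq k\,2^{d-1}$.
\end{thm}

\begin{proof}
Call a map $w:E\times\Z/k\to\{0,1\}$ a {\em table}. Choose pairwise disjoint nonempty open intervals $J_w\subset(-1,1)$, one for each table, and define semialgebraic sets
\[
S_l=\bigcup_{w}\ \bigcup_{\varepsilon\,:\,w(\varepsilon,l)=1}
\{(x,t)\in\Omega:\ t\in J_w,\ \sgn x_i=\varepsilon_i\text{ for all }i\}.
\]
Suppose $f_1,\ldots,f_m$ describe these sets. We only consider points of $\Omega$, so we may discard any $f_u$ that vanishes identically there. For each table $w$, choose $\tau_w\in J_w$ at which no leading coefficient $f_u^*$ vanishes, and put
\[
c(w)=\bigl(\sgn f_1^*(\tau_w),\ldots,\sgn f_m^*(\tau_w)\bigr)\in\{\pm1\}^m.
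\]
For each $\varepsilon\in E$, Lemma \ref{lem:test} gives a point $z_{w,\varepsilon}$ with $t=\tau_w$. This point belongs to $S_l$ exactly when $w(\varepsilon,l)=1$.

The signs of the $f_u$ at $z_{w,\varepsilon}$ depend only on $\varepsilon$ and $c(w)$. If $c(w)=c(w')$, then $z_{w,\varepsilon}$ and $z_{w',\varepsilon}$ therefore belong to the same sets $S_l$ for every $\varepsilon$, and so $w=w'$. Thus $c$ is injective. There are $2^{k|E|}$ tables, whence $m\geq k|E|=k(2^d-1)$.

For the generic bound, repeat the construction with $E^\circ$ in place of $E$. Suppose the description holds outside an algebraic set $W$ of dimension less than $d$, and let $g$ be a polynomial with zero set $W$. It does not vanish identically on $\Omega$. Include $g$ among the functions when choosing $\tau_w$ and $z_{w,\varepsilon}$, but not in the definition of $c(w)$. Since the elements of $E^\circ$ have no zero entries, Lemma \ref{lem:test} shows that all the test points lie outside $W$. The same argument then gives $m\geq k|E^\circ|=k\,2^{d-1}$.
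\end{proof}

\subsubsection*{Further questions}
We have not determined the exact value of $p(V)$. The error term comes from the spare colors and from the precision of a reading, and we do not expect either estimate to be sharp.

\begin{question}
Is $p(V)=2^d+O(d)$, uniformly for real algebraic sets $V$ of dimension $d$?
\end{question}

\begin{rem}
For affine space, the proof of Theorem \ref{thm:lower} works over any real closed field, since the leading coefficients are then polynomials. The upper bounds use the Stone--Weierstrass theorem in Proposition \ref{prop:separation}, and polynomial separation behaves differently over non-archimedean fields (see \cite{AAB}). Our upper bounds are proved only over $\R$.
\end{rem}

\begin{question}
Does Theorem \ref{thmintro:main} hold over every real closed field? In an abstract space of orderings of stability index $d$ in the sense of \textup{\cite{Marshall}}, is every constructible set described by $(1+o(1))2^{d-1}$ elements?
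\end{question}

\end{document}
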